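\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\pr{\partial}\def\les{\lesssim}\def\ep{\epsilon}\def\de{\delta}
\def\g{\mathbf g}\def\gam{\mathbf g_{a,m}}\def\dhor{\delta_{\mathcal H}}
\def\MM{\mathcal M}\def\Mtrap{\mathcal M_{\mathrm{trap}}}
\def\CC{\mathcal C}\def\DD{\mathcal D}\def\KK{\mathcal K}\def\NN{\mathcal N}\def\YY{\mathcal Y}
\def\E{\mathbf E}\def\M{\mathbf M_\delta}\def\EM{\mathbf{EM}_\delta}\def\EMF{\mathbf{EMF}_\delta}
\def\EMt{\widetilde{\mathbf{EM}}_\delta}
\def\R{\mathbb R}\def\mm{\mathfrak m}\def\Err{\mathrm{Err}}\def\Op{\mathbf{Op}}
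\def\sH{\mathsf H}\def\sK{\mathsf K}\def\ff{\mathsf f}\def\cc{\mathsf c}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1.}}

\begin{document}

\title[Sharp energy-Morawetz estimates in perturbations of Kerr]{Sharp energy-Morawetz estimates for the wave equation in $C^1$ perturbations of Kerr}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove energy and Morawetz estimates, at the regularity of the energy norm, for the scalar wave equation on metrics that are $C^1$ close to a Kerr metric with $|a|<m$. Decay in time is needed only near the trapped null geodesics. There, the perturbation and its first derivatives must be square integrable in time, and its time derivative must be integrable. Examples show that neither decay condition, nor the regularity, can be lowered. For smoother perturbations, we prove that no decay in time is needed at all if one derivative is lost.
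\end{abstract}

\maketitle

\section{Introduction}

\subsection{Scalar waves and the stability of Kerr}

In Boyer--Lindquist coordinates, the Kerr metric $\gam$ is given by
\begin{equation}\label{eq:kerr}
(r^2+a^2\cos^2\theta)\,\gam^{-1}=\Delta\,\pr_r^2-\frac{\big((r^2+a^2)\pr_t+a\pr_\phi\big)^2}{\Delta}+\pr_\theta^2+\Big(a\sin\theta\,\pr_t+\frac{\pr_\phi}{\sin\theta}\Big)^2,
\end{equation}
where $\Delta=r^2-2mr+a^2$. For $|a|<m$ it describes a black hole with event horizon at $r_+=m+\sqrt{m^2-a^2}$. The nonlinear stability of this family in the full range $|a|<m$ is the subject of the recent preprints of Hintz \cite{Hi3} and Szeftel \cite{Sz}. The basic linear problem behind it is to bound the energy, and its local integral in time, for solutions of
\begin{equation}\label{eq:wave}
\Box_\g\psi=F,
\end{equation}
with $\g$ close to $\gam$. This paper determines how much regularity, and how much decay in time, such bounds require of $\g$.

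\subsection{State of the art on energy-Morawetz estimates}

\subsubsection{Kerr}
The estimates are due to Dafermos--Rodnianski \cite{DR}, Tataru--Tohaneanu \cite{TT} and Andersson--Blue \cite{AB} for $|a|\ll m$, and to Dafermos--Rodnianski--Shlapentokh-Rothman \cite{DRSR} for $|a|<m$. See He--Klainerman \cite{HeK} for a physical space approach. Holzegel--Kauffman \cite{HK} allow small first order terms that do not decay in time.

\subsubsection{Perturbations of Kerr with $|a|\ll m$}
Lindblad--Tohaneanu \cite{LT} proved an inequality of the same form as \eqref{eq:intro} below, for small $|a|/m$ and for perturbations that are small in $C^{3,\alpha}$ near $r=3m$.

\subsubsection{Perturbations of Kerr with $|a|<m$}
Our starting point is the theorem of Ma--Szeftel \cite[Theorem 4.1]{MS}. It assumes that the perturbation and two of its derivatives decay like $\tau^{-1-\de_{\rm dec}}$ on bounded sets of $r$. It closes only after one commutation, so the data must have two derivatives in $L^2$. Quasilinear equations are treated at high regularity by Dafermos--Holzegel--Rodnianski--Taylor \cite{DHRT}. The works \cite{Hi1,Hi2} on linear waves and \cite{MS2} on the Teukolsky equations also concern metrics that settle down to Kerr, at higher regularity. Shlapentokh-Rothman--Tohaneanu \cite{ST} bound commuted energies on stationary, axisymmetric $C^1$ perturbations, a class which allows stable trapping.

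\subsection{First version of the main results}

Let $h$ denote the perturbation of the metric, $\Sigma(\tau)$ a hyperboloidal foliation, and $\Mtrap$ a neighborhood of the trapped null geodesics. Set
\begin{equation}\label{eq:beta}
\beta(\tau):=\sup_{\Sigma(\tau)\cap\Mtrap}\Big(|\pr_\tau h|+|h|^2+|\pr h|^2\Big).
\end{equation}
The energy $\E$, the energy-Morawetz-flux norm $\EMF$ and the norm $\NN_\de$ of the right-hand side are defined in Section \ref{sec:norms}.

\begin{theorem}[Main results, rough version]\label{thm:rough}
Let $|a|<m$.
\begin{enumerate}
\item If $h$ is small in a weighted $C^1$ norm, then the solutions of \eqref{eq:wave} satisfy
\begin{equation}\label{eq:intro}
\EMF[\psi](\tau_1,\tau_2)\le C\exp\Big(C\int_{\tau_1}^{\tau_2}\beta\,d\tau\Big)\Big(\E[\psi](\tau_1)+\NN_\de[\psi,F](\tau_1,\tau_2)\Big).
\end{equation}
\item A bound uniform in time is false if $\pr_\tau h$ is allowed any non-integrable decay rate, or if $h$ is allowed any rate that is not square integrable. Smallness in $C^{0,\alpha}$, $\alpha<1$, does not suffice even locally in time.
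\item If $h$ is small in a weighted $C^N$ norm, with no decay in time, then a bound uniform in time holds with one more derivative on the right-hand side.
\end{enumerate}
\end{theorem}

The precise statements are Theorems \ref{thm:main}, \ref{thm:sharp} and \ref{thm:nodecay}.

\begin{remark}[Comparison with earlier work]
The metrics of \cite{MS} are covered by (1), see Remark \ref{rem:MS}. Compared with \cite{MS}, part (1) uses one derivative less of the solution and one less of the metric. Near trapping it allows $|\pr^{\le1}h|\les\ep\tau^{-\frac12-\de}$ with $|\pr_\tau h|\les\ep\tau^{-1-\de}$, and elsewhere it needs no decay in time. Compared with \cite{LT}, it removes the restriction $|a|\ll m$ and replaces $C^{3,\alpha}$ by $C^1$. On the other hand, \cite{LT} works on asymptotically flat slices and allows long range perturbations at spatial infinity, which we do not consider. We know of no earlier estimate like (3) for time dependent metrics that do not converge. We do not claim that the loss in (3) is optimal, but (2) shows that some loss is necessary.
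\end{remark}

\subsection{Strategy of the proof}

As in \cite{MS}, we combine an estimate that is conditional on lower order terms with a bound for these terms deduced from the Kerr case.

\subsubsection{The conditional estimate}
We construct a positive function $e$ on the null cone of Kerr that decreases along the geodesic flow, and that differs from a multiple of the Killing energy by a term vanishing to second order on the trapped set. Such a function can exist because trapped frequencies are not superradiant \cite{DRSR}. We quantize $e$ on time slices, in the spirit of \cite{TT}. That quadratic vanishing leads to the quantity \eqref{eq:beta} is an observation of \cite{LT}. To reach $C^1$ metrics, we apply the two vanishing factors separately to a half-wave of the \emph{perturbed} operator. Every error is then a first commutator with a Lipschitz function.

\subsubsection{The lower order terms}
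Moving $(\Box_\g-\Box_{\gam})\psi$ to the right-hand side costs a derivative. We instead test the equation against an advanced solution on Kerr, so that the loss falls on the test function. This solution is singular at the future horizon, but the singular part of the resulting error is a total derivative.

\subsubsection{Perturbations without decay}
We show that the unstable manifold of the trapped set persists, and that a defining function of it gains a derivative when applied to $\psi$. Defining functions are used in this way in \cite{Dy2} for stationary problems and in \cite{Hi1} for asymptotically stationary ones; see also \cite{HK}.

\subsection{Structure of the rest of the paper}
Sections \ref{sec:prelim} and \ref{sec:basic} contain the setting and the physical space estimates. In Section \ref{sec:main} we state the results and reduce the main theorem to Theorem \ref{thm:cond} and Proposition \ref{prop:low}. The former is proved in Sections \ref{sec:symbol}--\ref{sec:cond} and the latter in Section \ref{sec:low}. Sections \ref{sec:sharp} and \ref{sec:nodecay} prove parts (2) and (3) of Theorem \ref{thm:rough}.

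\section{Preliminaries}\label{sec:prelim}

\subsection{Normalized coordinates}

The radii of the null geodesics of Kerr with constant $r>r_+$ form a compact subset of $(r_+,4m]$, the \emph{photon region}. Fix any compact interval $I\subset(r_+,10m]$ containing it in its interior.

We use the coordinates $(\tau,r,\theta,\tilde\phi)$ of \cite[Lemma 2.1]{MS}. The differences $\tau-t$ and $\tilde\phi-\phi$ are functions of $r$, which we arrange to vanish near $I$. The coordinates are regular across the future horizon, and the level sets $\Sigma(\tau)$ of $\tau$ are spacelike. For $r\ge13m$, the Boyer--Lindquist radial derivative is
\[
\bar\pr_r=\pr_r-\Big(\frac{r^2+a^2}\Delta-\frac{m^2}{r^2}\Big)\pr_\tau-\frac a\Delta\pr_{\tilde\phi}.
\]
We set
\[
\MM=\{r\ge r_+(1-\dhor)\},\quad \mathcal A=\pr\MM,\quad \Mtrap=\{r\in I\},\quad \mathcal S_\rho=\{\tau+r=\rho\},
\]
and append $(\tau_1,\tau_2)$ to denote the part where $\tau_1\le\tau\le\tau_2$.

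Let $x\in\R^3$ have polar coordinates $(r,\theta,\tilde\phi)$ and let $x^0=\tau$. Components and integrals refer to $(x^0,x)$ and to Lebesgue measure. We write $\pr=(\pr_\tau,\pr_x)$, and $\nabla$ for the angular part of $\pr_x$. Define
\[
G^{\mu\nu}=\sqrt{|\g|}\,\g^{\mu\nu},\qquad P=\pr_\mu G^{\mu\nu}\pr_\nu,\qquad p=G^{\mu\nu}\xi_\mu\xi_\nu,
\]
and let $G_0,P_0,p_0$ be the same objects for Kerr. Then \eqref{eq:wave} reads $P\psi=f$ with $f=\sqrt{|\g|}F$, and
\begin{equation}\label{eq:G0}
G_0^{00}\simeq-r^{-2},\qquad G_0^{0i}=-x^i/r+O(r^{-1}),\qquad G_0^{ij}=\de^{ij}+O(r^{-1}).
\end{equation}

\subsection{Choices of constants}
We fix $|a|<m$, $0<\de\le1$ and $I$. The constant $\dhor$ is small in terms of these, and $\ep$ is chosen last. Implicit constants never depend on $\ep,\tau_1,\tau_2$. The metric and the solutions are smooth, but only the stated norms enter the estimates. We may assume that $\psi$ is real.

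\subsection{Assumptions on the perturbed metric}

Let $h=G-G_0$. In four dimensions $G$ determines $\g$, and $\sqrt{|\g|}\simeq1$ when $h$ is small.

\begin{assumption}\label{ass}
There is a continuous $\beta_\infty:\R\to[0,1]$ with $\int\beta_\infty\,d\tau\le1$ such that
\[
|\pr^{\le1}h^{00}|\le\ep r^{-2},\qquad |\pr^{\le1}h^{0i}|\le\ep\big(r^{-1-\de}+r^{-1}\beta_\infty^{1/2}\big),\qquad |\pr^{\le1}h^{ij}|\le\ep\big(r^{-1-\de}+\beta_\infty\big).
\]
\end{assumption}

One may take $\beta_\infty=0$, so no decay in time is imposed. For small $\ep$, the hypersurfaces $\Sigma(\tau)$ and $\mathcal A$ are spacelike, and $\mathcal S_\rho$ is uniformly spacelike where $r$ is large.

\begin{remark}\label{rem:MS}
The assumptions of \cite[Section 2.4.1]{MS} involve quantities which, with their weighted derivatives, obey $|\Gamma_b|\les\ep r^{-1}\tau^{-1-\de_{\rm dec}}$ and $|\Gamma_g|\les\ep\min(r^{-2}\tau^{-(1+\de_{\rm dec})/2},r^{-1}\tau^{-1-\de_{\rm dec}})$. In our components they give
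\[
\g^{00}-\gam^{00}=\Gamma_g,\qquad \g^{-1}-\gam^{-1}=\pr_r\otimes Y+Y\otimes\pr_r+r\Gamma_g,
\]
with $Y=r\Gamma_b$ tangent to $\Sigma(\tau)$. Since $\gam(\pr_r,\pr_{x^i})=O(r^{-1})$, the ratio of the volume forms is $1+r\Gamma_g$. Hence $h^{00}=\Gamma_g$, $h^{0i}=r\Gamma_g$ and $h^{ij}=r\Gamma_b$. Up to constants, Assumption \ref{ass} holds for $\tau\ge1$ with $\beta_\infty\simeq\tau^{-1-\de_{\rm dec}}$, and $\int_1^\infty\beta\les\ep$.
\end{remark}

\subsection{Energy, Morawetz and flux norms}\label{sec:norms}

Introduce the vectorfield
\begin{equation}\label{eq:Z}
Z=k(r)\pr_t-a\pr_\phi,\qquad k=\frac{2r\Delta}{r-m}-r^2-a^2,\qquad k'=2(r-m)+\frac{2m(m^2-a^2)}{(r-m)^2}.
\end{equation}
With all spacetime and flux integrals restricted to $\tau_1\le\tau\le\tau_2$, define
\begin{align*}
\E[\psi](\tau)&=\int_{\Sigma(\tau)}|\pr_x\psi|^2+r^{-2}\big(|\pr_\tau\psi|^2+|\psi|^2\big),\\
\M[\psi]&=\int_{\MM\setminus\Mtrap}\Big(\frac{|\pr\psi|^2}{r^{1+\de}}+\frac{|\nabla\psi|^2}r\Big)+\int_{\Mtrap}\big(|\pr_r\psi|^2+|Z\psi|^2\big)+\int_\MM\frac{|\psi|^2}{r^{3+\de}},\\
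\mathbf F[\psi]&=\int_{\mathcal A}|\pr\psi|^2+\limsup_{\rho\to\infty}\int_{\mathcal S_\rho}|\pr\psi|^2,\qquad
\NN_\de[\psi,F]=\int_\MM r^{1+\de}|F|^2+\int_{\Mtrap}|F||\pr_\tau\psi|.
\end{align*}
The second term of $\mathbf F$ is the flux at null infinity. We put $\EM=\sup_{[\tau_1,\tau_2]}\E+\M$, $\EMF=\EM+\mathbf F$, and
\[
\DD:=\E[\psi](\tau_1)+\NN_\de[\psi,F]+\int_{\Mtrap(\tau_1,\tau_2)}\beta(\tau)|\pr\psi|^2 .
\]

\section{Basic estimates for the wave equation}\label{sec:basic}

\subsection{Generalized currents}

For a vectorfield $X$ and a function $w$, both independent of $\tau$, let
\[
J^\mu=G^{\mu\nu}\pr_\nu\psi\,(X\psi+w\psi)-\tfrac12X^\mu G(d\psi,d\psi)-\tfrac12G_0^{\mu\nu}\pr_\nu w\,\psi^2 .
\]
Then
\begin{equation}\label{eq:div}
\pr_\mu J^\mu=f\,(X\psi+w\psi)+\KK,
\end{equation}
where
\[
\KK=\Big(G^{\alpha\nu}\pr_\alpha X^\mu-\tfrac12\pr_\alpha(X^\alpha G^{\mu\nu})+wG^{\mu\nu}\Big)\pr_\mu\psi\pr_\nu\psi+h(d\psi,dw)\psi-\tfrac12(P_0w)\psi^2 .
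\]
Let $\KK_0$ be $\KK$ for $h=0$. Its quadratic form in $d\psi$ takes the value $\frac12H_{p_0}\xi(X)$ on a null covector $\xi$. Here $H_ps=\{p,s\}=\pr_\xi p\,\pr_xs-\pr_xp\,\pr_\xi s$.

\begin{lemma}\label{lem:mult}
\begin{enumerate}
\item There are $r_1>r_+$ and a stationary future timelike vectorfield $X_{\rm red}$ such that, with $w=0$, $\KK_0\gtrsim|\pr\psi|^2$ for $|r-r_+|\le r_1-r_+$.
\item Let $L$ be large, $c_0>0$, and
\begin{equation}\label{eq:far}
X=A\pr_\tau+\ff\,\bar\pr_r,\qquad w=\ff/r,\qquad \ff=c_0\big(1-(L/r)^\de\big).
\end{equation}
For large $r$ we have $\KK_0\gtrsim r^{-1-\de}|\pr\psi|^2+r^{-1}|\nabla\psi|^2+r^{-3-\de}\psi^2$. If $A$ is also large, then $X$ is timelike there and, with $C$ independent of $A$,
\begin{equation}\label{eq:J0}
-J^0\ge C^{-1}A\big(|\pr_x\psi|^2+r^{-2}|\pr_\tau\psi|^2\big)-Cr^{-2}\psi^2 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
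Part (1) is the redshift estimate \cite[Theorem 7.1]{DR}. For (2), $A\pr_\tau$ does not contribute to $\KK_0$. In Minkowski space the bulk term equals
\[
\tfrac12\ff'\big((\pr_t\psi)^2+(\bar\pr_r\psi)^2\big)+\big(\ff/r-\tfrac12\ff'\big)|\nabla\psi|^2-\tfrac1{2r}\ff''\psi^2 .
\]
In Kerr it changes by $c_0\,O(r^{-2}|\pr\psi|^2+r^{-4}\psi^2)$ for $r\ge L$, uniformly in $L$. This is absorbed for large $L$, because $\ff'$ and $-r\ff''$ are at least $c_0\de Lr^{-2}$. The bound \eqref{eq:J0} follows from \eqref{eq:G0} and Assumption \ref{ass}.
\end{proof}

\subsection{Control of error terms}

Assumption \ref{ass} gives, for any $\psi$ and $\varphi$,
\begin{equation}\label{eq:hbound}
\sum_{\mu,\nu}|\pr^{\le1}h^{\mu\nu}||\pr_\mu\psi||\pr_\nu\varphi|\les\ep\,n[\psi]\,n[\varphi],\qquad n[\psi]^2:=r^{-1-\de}|\pr\psi|^2+\beta_\infty|\pr_x\psi|^2 .
\end{equation}

\begin{lemma}\label{lem:err}
Suppose that $(X,w)$ is given by \eqref{eq:far} for large $r$, with $c_0\ge0$. Then $\int_{\MM\setminus\Mtrap}|\KK-\KK_0|\les\ep\,\EM[\psi]$. If $(X,w)=(A\pr_\tau,0)$ on $\Mtrap$, then $|\KK|\les\beta|\pr\psi|^2$ there.
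\end{lemma}

\begin{proof}
We have $X=O(1)$, $\pr_iX^0=O(r^{-1-\de})$, and $\pr_iX^j,w,r\pr w=O(r^{-1})$. Apply \eqref{eq:hbound}, counting $r^{-1}\psi$ as a spatial derivative, and use $\int\beta_\infty\le1$. On $\Mtrap$, $\KK=-\frac A2\pr_\tau h(d\psi,d\psi)$.
\end{proof}

\subsection{Local energy estimate and fluxes}

\begin{lemma}\label{lem:local}
If $\tau_2-\tau_1\le1$, then $\EMF[\psi]\les\E[\psi](\tau_1)+\int r^{1+\de}|F|^2$. For all $\tau_1<\tau_2$ we have $\mathbf F[\psi]\les\EM[\psi]+\int r^{1+\de}|F|^2$.
\end{lemma}

\begin{proof}
Take $w=0$ and a timelike $X$ equal to $\pr_\tau$ for large $r$. Integrate \eqref{eq:div} over $\MM(\tau_1,\tau)\cap\{\tau+r\le\rho\}$. The boundary terms are coercive, and $|\KK|$ is bounded by the energy density. On a unit time interval, $\int r^{-1-\de}|\pr\psi|^2$ is bounded by the energy and the supremum of the fluxes through $\mathcal S_{\rho'}$, $\rho'\le\rho$. This handles $fX\psi$. The term $r^{-2}\psi^2$ is recovered by integrating $\pr_\tau\psi$. Gr\"onwall's inequality gives the first bound, uniformly in $\rho$. For the second, cut $X$ off near $\Mtrap$ and use Lemma \ref{lem:err}.
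\end{proof}

In particular, $\EMF[\psi](\tau_1,\tau_2)$ is finite whenever $\DD$ is.

\subsection{Estimates in Kerr}

The following is \cite[Theorem 3.1 and Section 3.3]{DRSR} for $f=0$. For zero data it is \cite[Lemma 8.1 and Section 3.4]{MS}, and the general case follows by linearity. See also \cite{DHRT}.

\begin{theorem}\label{thm:kerr}
There is a compact interval $I'\subset(r_+,\infty)$ with the following property. If $P_0\psi=f$ and $f$ vanishes near $\Sigma(\tau_1)\cap\{r\in I'\}$, then
\[
\int r^{-3-\de}\psi^2+\int_{r\notin I'}r^{-1-\de}|\pr\psi|^2\les\E[\psi](\tau_1)+\int r^{1+\de}f^2+\int_{r\in I'}|\pr f|^2,
\]
where all integrals are over $\MM(\tau_1,\tau_2)\cap\{r\ge r_+\}$.
\end{theorem}

\begin{corollary}\label{cor:kerr}
If $f$ is smooth, with compact support in $\{r\le R\}$, then the retarded solution of $P_0\varphi=f$ satisfies $\int_{r\ge r_+}r^{-1-\de}(|\pr\varphi|^2+r^{-2}\varphi^2)\les_R\|f\|_{H^2}^2$.
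\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:kerr} to $\varphi$, $\pr_t\varphi$ and $\pr_\phi\varphi$. To recover $\pr_r\varphi$ and $\nabla\varphi$ on $I'$, multiply the equation by $\varphi$ times the square of a cutoff, and integrate by parts using \eqref{eq:kerr}.
\end{proof}

\section{Statement of the results and proof of the main theorem}\label{sec:main}

\subsection{Statement of the results}

\begin{theorem}[Energy-Morawetz in $C^1$ perturbations of Kerr]\label{thm:main}
Let $|a|<m$, let $\dhor$ be small, and let Assumption \ref{ass} hold with $\ep$ small enough. Then, for all $\tau_1<\tau_2$, the solutions of \eqref{eq:wave} satisfy
\begin{equation}\label{eq:main}
\EMF[\psi](\tau_1,\tau_2)\les\E[\psi](\tau_1)+\NN_\de[\psi,F](\tau_1,\tau_2)+\int_{\Mtrap(\tau_1,\tau_2)}\beta(\tau)|\pr\psi|^2 .
\end{equation}
In particular, \eqref{eq:intro} holds.
\end{theorem}

\begin{theorem}[Sharpness]\label{thm:sharp}
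Let $|a|<m$, let $\ep>0$ be small, and let $\mathfrak r:[1,\infty)\to(0,1]$ be nonincreasing. Below, $h$ is smooth and supported in $\Mtrap$, and $\sup_\psi$ is taken over the solutions of $\Box_\g\psi=0$ with $\E[\psi](1)=1$.
\begin{enumerate}
\item There is $h$ with $|\pr^jh|\les_j\ep\,\mathfrak r(\tau)$ for all $j$, such that $\sup_\psi\E[\psi](\tau)\gtrsim\exp\big(c\ep\int_1^\tau\mathfrak r\big)$, where $c=c(a,m)>0$.
\item There is $h$ with $|\pr^jh|\les_j\ep\,\mathfrak r(\tau)$ for all $j$ and $\int_1^\infty\sup_{\Sigma(\tau)}|\pr_\tau h|\,d\tau\les\ep$, such that $\sup_\psi\int_{\Mtrap(1,\tau)}|\pr_r\psi|^2\gtrsim\ep^2\int_2^\tau\mathfrak r^2$.
\item There are $h_n$, supported in $\Mtrap(1,2)$ and tending to $0$ in $C^{0,\alpha}$ for every $\alpha<1$, such that $\sup_\psi\E[\psi](2)\to\infty$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Energy-Morawetz without decay in time]\label{thm:nodecay}
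Let $|a|<m$. There are $N$ and $\ep>0$ such that, if
\begin{equation}\label{eq:assN}
|\pr^jh|\le\ep\,r^{-2-j}\quad\text{on }\MM,\qquad0\le j\le N,
\end{equation}
then, for all $\tau_1<\tau_2$, the solutions of \eqref{eq:wave} satisfy
\begin{equation}\label{eq:nodecay}
\EMF[\psi](\tau_1,\tau_2)+\int_{\Mtrap(\tau_1,\tau_2)}|\pr\psi|^2\les\E[\pr^{\le1}\psi](\tau_1)+\int_{\MM(\tau_1,\tau_2)}r^{1+\de}|\pr^{\le1}F|^2 .
\end{equation}
\end{theorem}

\subsection{Proof of Theorem \ref{thm:main}}

For $\Omega=\{r_+<r<R\}\subset\R^3$, let
\[
\EMt[\psi]:=\EM[\psi]+\int_{\tau_1}^{\tau_2}\Big(\|\psi\|^2_{H^{1/2}(\Omega)}+\|\pr_\tau\psi\|^2_{H^{-1}(\Omega)}\Big)d\tau .
\]
The next two statements are made under Assumption \ref{ass}.

\begin{theorem}[Conditional estimate]\label{thm:cond}
There are $R>\sup I'$ and $C$, independent of $\dhor$, such that for $\ep$ small enough
\[
\EMt[\psi]\le C\,\DD+C\int_{\MM(\tau_1,\tau_2)\cap\{r\le R\}}\psi^2 .
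\]
\end{theorem}

\begin{proposition}[Lower order terms]\label{prop:low}
Let $\varepsilon_0>0$. If $\dhor$, and then $\ep$, are small enough, and if $\tau_2-\tau_1$ is an integer, then
\[
\int_{\MM(\tau_1,\tau_2)\cap\{r\le R\}}\psi^2\le\varepsilon_0\,\EMt[\psi]+C_{\varepsilon_0}\DD .
\]
\end{proposition}

Taking $\varepsilon_0=1/(2C)$ gives $\EM[\psi]\les\DD$ when $\tau_2-\tau_1$ is an integer. Lemma \ref{lem:local} removes this restriction and adds the fluxes, which proves \eqref{eq:main}. The last term of \eqref{eq:main} is $\les\int\beta\,\E[\psi]\,d\tau$, so Gr\"onwall's inequality gives \eqref{eq:intro}. \qed

\section{A monotone symbol in Kerr}\label{sec:symbol}

\subsection{The null geodesic flow}

Let $\CC$ be the half of the cone $\{p_0=0\}\setminus0$ on which $\xi$ is positive on future timelike vectors. On $\CC$ we have $H_{p_0}\tau<0$. The flow parametrized by $\tau$ is generated by $\sH:=H_{p_0}/H_{p_0}\tau$.

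For $r>r_+$, write $\xi_0=\xi(\pr_t)$, $\xi_\phi=\xi(\pr_\phi)$, and set
\[
\Pi=(r^2+a^2)\xi_0+a\xi_\phi,\quad W=\frac{\Pi^2}\Delta,\quad\eta=\sqrt\Delta\,\xi(\bar\pr_r),\quad\sigma=\xi(Z),\quad\hat\sigma=\frac\sigma\Pi=\frac{2r\Delta}{r-m}\frac{\xi_0}\Pi-1 .
\]
Here $\Pi>0$ on $\CC$, since $(r^2+a^2)\pr_t+a\pr_\phi$ is future timelike. By \eqref{eq:kerr},
\[
r^2p_0=\eta^2-W+\mathcal L,\qquad\mathcal L=\xi_\theta^2+\big(a\sin\theta\,\xi_0+\xi_\phi/\sin\theta\big)^2,\qquad\pr_rW=\frac{2(r-m)}\Delta W\hat\sigma .
\]
With $H:=r^2H_{p_0}$, we obtain on $\CC$
\begin{equation}\label{eq:flow}
Hr=2\sqrt\Delta\,\eta,\qquad H\eta=\sqrt\Delta\,\pr_rW,\qquad H\hat\sigma=2\sqrt\Delta\,\eta\,(k'-2r\hat\sigma)\frac{\xi_0}\Pi .
\end{equation}
The trapped set is $K=\CC\cap\{\eta=\sigma=0\}$, and $\xi_0>0$ on $K$. Moreover,
\begin{equation}\label{eq:Pi}
\big|(r^2+a^2\cos^2\theta)\xi_0-\Pi\big|\le|a|\sqrt{\mathcal L}\le|a|\,\Pi/\sqrt\Delta .
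\end{equation}
Hence $\hat\sigma=-1+O(\sqrt\Delta)$ as $r\to r_+$, and $\hat\sigma=1+O(r^{-1})$ as $r\to\infty$.

\subsection{Construction of the symbol}

\begin{proposition}\label{prop:e}
There are a stationary pair $(X,w)$, a compact interval $I_0$ with $I\subset I_0\subset(r_+,\infty)$, and a smooth stationary function $e>0$ on $\CC$, homogeneous of degree $1$, such that:
\begin{enumerate}
\item for $r\notin I_0$, $e=\xi(X)$, and $(X,w)$ is one of the multipliers of Lemma \ref{lem:mult}, whose conclusions hold there;
\item $(X,w)=(A\pr_\tau,0)$ near $\Mtrap$, and $e-A\xi_0$ is a smooth multiple of $\eta\sigma$ near $K$;
\item $He>0$ on $\CC\setminus K$, and $He=c_1\eta^2+c_2\sigma^2$ for $r>r_+$, with smooth $c_1,c_2>0$.
\end{enumerate}
The constant $A$ may be taken as large as we wish.
\end{proposition}

\begin{proof}
\step1 \emph{Monotonicity.} Fix $0<s_0<1-m/r_+$. Let $\Upsilon$ be smooth, odd and nondecreasing, with $\Upsilon'(0)>0$ and $\Upsilon=1$ on $[s_0,\infty)$. By \eqref{eq:flow},
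\[
H\big(\eta\Upsilon(\hat\sigma)\big)=\frac{2(r-m)}{\sqrt\Delta}W\,\hat\sigma\Upsilon(\hat\sigma)+2\sqrt\Delta\,\Upsilon'(\hat\sigma)(k'-2r\hat\sigma)\frac{\xi_0}\Pi\,\eta^2 .
\]
Where $|\hat\sigma|\le s_0$ we have $\xi_0>0$ and, by \eqref{eq:Z}, $k'-2r\hat\sigma>0$. So the right-hand side is positive off $K$, and has the form stated in (3) near $K$.

For large $r$ we have $\Upsilon(\hat\sigma)=1$, and for any positive $\ff(r)$,
\[
H\big(\ff\,\xi(\bar\pr_r)\big)=2\ff\Big[\Big(\frac{\ff'}\ff-\frac{r-m}\Delta\Big)\eta^2+\frac{r-m}\Delta\hat\sigma W\Big].
\]
Since $0\le\eta^2\le W$ and $\hat\sigma=1+O(r^{-1})$, this is positive if $\ff'/\ff\ge C_0r^{-2}$ for a suitable $C_0$. For $L$ and then $R_0$ large, both $\sqrt\Delta$ and $1-(L/r)^\de$ satisfy this condition on $r\ge R_0$. Interpolating their logarithmic derivatives, we get an $\ff$ which satisfies it, equals $\sqrt\Delta$ for $r\le R_0$, and has the form \eqref{eq:far} for $r\ge2R_0$. Set
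\[
e_0=A\xi_0+\ff\,\xi(\bar\pr_r)\Upsilon(\hat\sigma).
\]
Then $He_0>0$ off $K$. For $A$ large, $e_0>0$ on $K$ and on $r\ge R_0$.

\step2 \emph{Positivity.} The function $n=(\xi_0^2+\xi_\phi^2)^{1/2}$ is conserved, and it is positive for $r>r_+$ because $\Pi>0$. Choose $c>0$ with $e_0>cn$ on $K$ and on $\{r=R_0\}$. Choose $\Psi>0$ with $\Psi'>0$, $\Psi(-\infty)=0$ and $\Psi(s)=s$ for $s\ge c$. Let $e_1=n\Psi(e_0/n)$ for $r\le R_0$, and $e_1=e_0$ for $r\ge R_0$. Then $e_1>0$, $He_1>0$ off $K$, and $e_1=e_0$ near $K$.

\step3 \emph{The horizon.} We claim that $e_1/|\xi|\to0$ uniformly as $r\to r_+$, with $|\xi|$ measured in regular coordinates. Near $r_+$ we have $e_0=A\xi_0-\eta$ and $\eta=\Pi/\sqrt\Delta+O(\sqrt\Delta|\xi|)$. Thus $e_1\les n+\sqrt\Delta|\xi|$. Consider a sequence in $\CC$ with $|\xi|=1$ that converges to a point over $r=r_+$. If $\Pi>0$ at the limit, then $e_0/n\to-\infty$, so $e_1\to0$. If $\Pi=0$ at the limit, then $\mathcal L=W-\eta^2\to0$. By \eqref{eq:Pi}, $n\to0$, and again $e_1\to0$.

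Let $\mathrm{Max}(s,t)=\int\max(s,ut)\chi(u)\,du$, where $\chi\in C_c^\infty(\frac12,2)$ is a probability density with mean $1$. For $s,t>0$, this function is smooth, positive and homogeneous of degree $1$. It equals $s$ for $s\ge2t$, and $t$ for $t\ge2s$. Its partial derivatives are nonnegative and never both zero.

We may assume $r_1<\inf I$. Rescale $X_{\rm red}$ so that $e_1\ge3\xi(X_{\rm red})$ at $r=r_1$. Define $e=e_1$ for $r\ge r_1$, $e=\mathrm{Max}(e_1,\xi(X_{\rm red}))$ for $r_+<r\le r_1$, and $e=\xi(X_{\rm red})$ for $r\le r_+$. By the claim, $e=\xi(X_{\rm red})$ near $r_+$. Since $H\xi(X_{\rm red})>0$ by Lemma \ref{lem:mult}, we have $He>0$ off $K$.

Away from $K$ one may take $c_1=c_2=He/(\eta^2+\sigma^2)$, so a partition of unity gives (3). Finally, let $(X,w)$ be any smooth pair with the prescribed values near the horizon, near $\Mtrap$ and near infinity, and take $I_0$ large.
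\end{proof}

\section{Microlocal calculus on $\Sigma(\tau)$}\label{sec:calc}

Fix $R>\sup(I_0\cup I')$ and cutoffs $\chi_0,\chi_1,\chi\in C_c^\infty(r_+,R)$ with values in $[0,1]$. We require that $\chi_0=1$ near $I_0$, and that each of the other two equal $1$ near the support of the preceding one. We write $\|\cdot\|$ for the $L^2(\R^3)$ norm and $\|\cdot\|_s$ for the $H^s(\R^3)$ norm. $\Op$ is the Weyl quantization on $\R^3$, and $\Psi^j$ the class of classical operators of order $j$. Homogeneous symbols are tacitly cut off near $\xi=0$ by a fixed even function.

\subsection{First order form of the equation}

Let
\[
\alpha=-1/G^{00},\qquad b^i=\alpha G^{0i},\qquad\gamma^{ij}=G^{ij}+\alpha G^{0i}G^{0j},\qquad\pi=-G^{0\nu}\pr_\nu\psi .
\]
Then $\alpha>0$ and $\gamma>0$. The pair $(u,\varpi)=(\chi\psi,\chi\pi)$ solves
\begin{equation}\label{eq:system}
\pr_\tau u=\alpha\varpi+b^i\pr_iu+f_1,\qquad\pr_\tau\varpi=\pr_i(b^i\varpi+\gamma^{ij}\pr_ju)+f_2-\chi f,
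\end{equation}
where $f_1=-b^i\pr_i\chi\,\psi$ and $f_2=O(|\pr^{\le1}\psi|)$ are supported in $\operatorname{supp}\chi'$.

We extend the Kerr coefficients $\alpha_0,b_0,\gamma_0$ from a neighborhood of $\operatorname{supp}\chi$ to $\R^3$, keeping them positive where required and constant outside a compact set. We cut off $\alpha-\alpha_0$, $b-b_0$ and $\gamma-\gamma_0$ outside that neighborhood. For $\xi\in\R^3$, let
\[
\kappa_h=\sqrt{\gamma(\xi,\xi)/\alpha},\qquad\kappa=\sqrt{\gamma_0(\xi,\xi)/\alpha_0},\qquad\lambda=b_0\cdot\xi+\alpha_0\kappa .
\]
Over $\operatorname{supp}\chi$, the cone $\CC$ is $\{\xi_0=\lambda\}$. So stationary functions on $\CC$ are functions on $T^*\R^3\setminus0$, and on them
\begin{equation}\label{eq:sH}
\sH s=\{s,\lambda\},\qquad H_{p_0}=-2\kappa\,\sH .
\end{equation}

\subsection{Operators with $C^1$ coefficients}

We use the Calder\'on--Coifman--Meyer estimate \cite{Ca,CM}: for $Y\in\Psi^1$,
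\begin{equation}\label{eq:CM}
\|[Y,\cc]z\|\le C_Y\|\cc\|_{W^{1,\infty}}\|z\|,
\end{equation}
where $C_Y$ is bounded by finitely many seminorms of the symbol of $Y$.

Call $\cc(\tau,x)$ a \emph{small coefficient} if $|\pr^{\le1}\cc|\les\ep$ everywhere and $|\pr^{\le1}\cc|\les\beta^{1/2}$ for $r\in I$. Let $\mathcal R^j$ be the class of sums $\sum_l\cc_lY_l$. Here the $Y_l\in\Psi^j$ are independent of $\tau$, with seminorms growing polynomially in $l$, and the $\cc_l$ are small coefficients with constants decreasing rapidly in $l$. Expanding in spherical harmonics of $\xi/|\xi|$, we see that the left quantization $\Op_L(\kappa_h-\kappa)$ lies in $\mathcal R^1$.

Fix $\vartheta(r)$ vanishing near the photon region and equal to $1$ near the closure of $\{r\notin I\}$. Set
\[
\|z\|_*=\ep\big(\|\vartheta z\|+\|z\|_{-1}\big)+\beta^{1/2}\|z\| .
\]
Operators in $\Psi^0$ are bounded for this norm. We call $T$ \emph{negligible of order $j$} if $\|Tz\|\les\|\langle D\rangle^jz\|_*$. Since $\beta\les\ep$, a negligible operator of order $0$ has norm $\les\ep^{1/2}$ on $L^2$.

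\begin{lemma}\label{lem:calc}
Let $T\in\mathcal R^j$ and $T'\in\Psi^{j'}+\mathcal R^{j'}$, with $j,j'\in\{0,1\}$.
\begin{enumerate}
\item $T$ and $\pr_\tau T$ are negligible of order $j$.
\item If $j+j'\ge1$, then $TT'$ and $T'T$ equal the left quantization of the product of the principal symbols, up to negligible operators of order $j+j'-1$.
\item If $j=1$ and $T$ has a real principal symbol, then $\|T-T^*\|_{L^2\to L^2}\les\ep$.
\end{enumerate}
\end{lemma}

\begin{proof}
Split a small coefficient as $\cc=\cc'+\cc''$, with $\cc'$ supported in $I$ and $\cc''$ supported in the interior of $\{\vartheta=1\}$. Then $\|\cc z\|+\|(\pr\cc)z\|\les\|z\|_*$, which gives (1). For $Y\in\Psi^1$,
\[
[Y,\cc]z=[Y,\cc']z+[Y,\cc'']\vartheta z-\cc''Y(1-\vartheta)z .
\]
By \eqref{eq:CM}, and pseudolocality for the last term, $[Y,\cc]$ is negligible of order $0$. For $B\in\Psi^0$, so is $[B,\cc]Y=[BY,\cc]-B[Y,\cc]$. We may therefore move all coefficients to the left in $TT'$, $T'T$ and $T^*$. The smooth calculus then gives (2) and (3).
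\end{proof}

\subsection{The half-wave}

Define
\[
\sK_0=\Op\Big(\kappa+i\,\frac{\{b_0\cdot\xi,\kappa\}+\kappa\operatorname{div}b_0}{2\alpha_0\kappa}\Big),\qquad\sK=\sK_0+\Op_L(\kappa_h-\kappa),\qquad v=\varpi+i\sK u .
\]
For $0\le s\le1$, $\sK-\sK_0$ has norm $O(\ep)$ from $H^s$ to $H^{s-1}$.

A \emph{test symbol} is a real, stationary symbol, homogeneous of degree $0$, which vanishes on $K$ and is supported in the interior of $\{\chi_1=1\}$. If $s$ is a test symbol, so is $\sH s$. We write $v_s=\Op(s)(\chi_1v)$, and $[s]=\langle\Op(s)v,v\rangle$ for any real symbol $s$. The basic test symbols are
\[
s_1=\chi_0\,\eta/\kappa,\qquad s_2=\chi_0\,\sigma/\kappa .
\]
On $K$ we have $\pr_r\lambda=0$ in polar coordinates, and hence
\begin{equation}\label{eq:bracket}
\{s_1,s_2\}=\kappa^{-2}\sqrt\Delta\,k'\xi_0>0\quad\text{on }K .
\end{equation}
Finally, define the following functions of $\tau$:
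\begin{align*}
\ell&=\|\psi\|^2_{L^2(r\le R)}+\|\varpi\|_{-1}^2,\\
\mm&=\int_{\Sigma(\tau)}(1-\chi_0^2)\Big(\frac{|\pr\psi|^2}{r^{1+\de}}+\frac{|\nabla\psi|^2}r+\frac{\psi^2}{r^{3+\de}}\Big)+\|v_{s_1}\|^2+\|v_{s_2}\|^2+\ell,\\
\Err^2&=\ell+\ep\,\mm+\beta\|\pr\psi\|^2_{L^2(r\in I)}+\|\chi f\|^2 .
\end{align*}
Note that $\|v\|_{-1}^2\les\ell$ and $\|v\|^2+\ell\les\E$.

\begin{lemma}\label{lem:m}
For a smooth function $\zeta(r)$, constant for small and for large $r$,
\begin{equation}\label{eq:equiv}
\|\zeta v\|^2+\ell\simeq\|\zeta\chi\,\pr\psi\|^2+\ell .
\end{equation}
Moreover, $\|v_s\|^2\les\mm$ for every test symbol $s$, and
\begin{equation}\label{eq:gain}
\|\vartheta\pr\psi\|^2_{L^2(r\le R)}+\|u\|^2_{1/2}+\|\pr_\tau u\|^2_{-1}\les\mm,\qquad\|v\|_*+\|\langle D\rangle u\|_*\les\Err .
\end{equation}
\end{lemma}

\begin{proof}
Up to $O(\|u\|)$, the real and imaginary parts of $\zeta v$ are $\zeta\varpi$ and $\Op_L(\kappa_h)(\zeta u)$. Ellipticity gives \eqref{eq:equiv}. In particular $\|(1-\chi_0)v\|^2\les\mm$.

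The common zero set of $s_1$, $s_2$ and $1-\chi_0$ is $K$, and $ds_1,ds_2$ are independent there by \eqref{eq:bracket}. So every symbol of degree $0$ vanishing on $K$ is a combination of these three with smooth coefficients. This gives $\|v_s\|^2+\|\vartheta v\|^2\les\mm$. With \eqref{eq:equiv}, we get the bound for $\vartheta\pr\psi$ and the second inequality of \eqref{eq:gain}. The bound for $\pr_\tau u$ follows from \eqref{eq:system}.

By \eqref{eq:bracket}, for $C$ large,
\[
\{s_1,s_2\}+C|\xi|^{-1}\big(s_1^2+s_2^2+(1-\chi_0)^2\big)\gtrsim|\xi|^{-1}.
\]
The first term is the principal symbol of $i[\Op(s_1),\Op(s_2)]$. G\aa rding's inequality therefore gives $\|v\|^2_{-1/2}\les\|v_{s_1}\|\|v_{s_2}\|+\mm\les\mm$. Taking the imaginary part of $v$ bounds $\|u\|_{1/2}$.
\end{proof}

\begin{lemma}\label{lem:half}
Let $s,s'$ be test symbols. Then $\Re\langle v_s,v_{s'}\rangle=[ss']+O(\ell)$, and
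\begin{align}
\frac d{d\tau}\Re\langle v_s,v_{s'}\rangle&=\big[\kappa^{-1}\sH(\kappa ss')\big]+O(\mm^{1/2}\Err),\label{eq:egorov}\\
\int v_sv_{s'}\,dx&=\frac d{d\tau}O(\ell^{1/2}\E^{1/2})+O(\mm^{1/2}\Err).\label{eq:osc}
\end{align}
If $V$ is a stationary vectorfield and $s=\xi(V)/\kappa$ is a test symbol, then
\begin{equation}\label{eq:V}
\|V\psi-\Re v_s\|\les\Err .
\end{equation}
\end{lemma}

\begin{proof}
The first claim holds because the symmetrized Weyl product of $s$ and $s'$ is $ss'$ modulo order $-2$.

\step1 \emph{The equation for $v$.} Define $i\Lambda z=\pr_i(b^iz)+i\sK(\alpha z)$. By \eqref{eq:system},
\[
\pr_\tau v-i\Lambda v=\mathsf Ru+i(\pr_\tau\sK)u+i\sK f_1+f_2-\chi f,\qquad\mathsf R=\pr_j\gamma^{jl}\pr_l+i\sK b^j\pr_j-i\pr_jb^j\sK+\sK\alpha\sK .
\]
Let $\mathsf R_0,\Lambda_0$ be these operators in Kerr. The principal symbol of $\mathsf R$ is $-\gamma(\xi,\xi)+\alpha\kappa_h^2=0$, and likewise for $\mathsf R_0$. By Lemma \ref{lem:calc}, $\mathsf R-\mathsf R_0$ is negligible of order $1$.

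Write $\kappa+\kappa'$ for the Weyl symbol of $\sK_0$. The part of order $1$ of the Weyl symbol of $\mathsf R_0$ is
\[
i\{\kappa,b_0\cdot\xi\}-i\kappa\operatorname{div}b_0+2\alpha_0\kappa\kappa'=0,
\]
so $\mathsf R_0\in\Psi^0$. Also $\chi_1f_2=0$, and $\chi_1\sK f_1=[\chi_1,\sK]f_1$ is $O(\ell^{1/2})$ in $L^2$. By \eqref{eq:gain},
\begin{equation}\label{eq:veq}
\|\chi_1(\pr_\tau v-i\Lambda v)\|\les\Err .
\end{equation}

Modulo order $-1$, the Weyl symbol of $i\Lambda_0$ is
\[
i\lambda+\tfrac12\operatorname{div}b_0+i\alpha_0\kappa'+\tfrac12\{\kappa,\alpha_0\}=i\lambda+\frac{\sH\kappa}{2\kappa}.
\]
By Lemma \ref{lem:calc}, $\Lambda-\Lambda_0$ is the sum of an element of $\mathcal R^1$ with real principal symbol and a negligible operator of order $0$. Its commutators with $\Psi^0$ are thus negligible of order $0$, and
\begin{equation}\label{eq:sym}
i\Lambda+(i\Lambda)^*=\Op(\kappa^{-1}\sH\kappa)+\Psi^{-1}+O_{L^2\to L^2}(\ep^{1/2}).
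\end{equation}
Applying $\Op(s)\chi_1$ and using \eqref{eq:veq} and \eqref{eq:sH}, we find
\begin{equation}\label{eq:vs}
\pr_\tau v_s=i\Lambda v_s+v_{\sH s}+O_{L^2}(\Err).
\end{equation}
Now \eqref{eq:egorov} follows from \eqref{eq:sym}, \eqref{eq:vs} and the first claim. Each error is paired with $v_s$ or $v_{s'}$, which are $O(\mm^{1/2})$ in $L^2$.

\step2 \emph{Proof of \eqref{eq:osc}.} By \eqref{eq:vs}, $\pr_\tau v_s=i\Lambda_0v_s+O_{H^{-1}}(\Err)$, and the same holds for $s'$. Let $B=\Op((2i\alpha_0\kappa)^{-1})\in\Psi^{-1}$. The transpose $\Lambda_0^t$ has principal symbol $\lambda(x,-\xi)$, and $\lambda(x,\xi)+\lambda(x,-\xi)=2\alpha_0\kappa$. Hence $i(B\Lambda_0+\Lambda_0^tB)=1+\Psi^{-1}$, and
\[
\frac d{d\tau}\int(Bv_s)v_{s'}\,dx=\int v_sv_{s'}\,dx+O(\mm^{1/2}\Err).
\]
The integral on the left is $O(\ell^{1/2}\E^{1/2})$.

\step3 \emph{Proof of \eqref{eq:V}.} Up to $O(\Err)$ in $L^2$, we have $v=\varpi+i\Op(\kappa)u$ and $V\psi=V^0\alpha_0\varpi+Y^j\pr_ju$, with $Y^j=V^0b_0^j+V^j$. Moreover $s=V^0\alpha_0+Y\cdot\xi/\kappa$. A real even symbol maps real functions to real functions, and a real odd symbol maps them to imaginary ones. Taking the real part of $v_s$ gives \eqref{eq:V}.
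\end{proof}

\section{Proof of Theorem \ref{thm:cond}}\label{sec:cond}

Let $\mathcal X=\sup\E+\int\mm\,d\tau$, which is finite. By \eqref{eq:gain}, and \eqref{eq:V} applied to $\chi_0\sqrt\Delta\,\bar\pr_r$ and $\chi_0Z$,
\begin{equation}\label{eq:X}
\EMt[\psi]\les\mathcal X+\DD .
\end{equation}
So it suffices to bound $\mathcal X$. No constant below depends on $\dhor$.

\step1 \emph{The energy functional.} Take $(X,w)$ and $e$ from Proposition \ref{prop:e}. By its parts (1) and (2), there are test symbols $s_1',s_2'$ with
\[
\kappa^{-1}\big(e-\xi(X)\big)=s_1s_1'+s_2s_2' .
\]
Define
\[
\mathcal Q(\tau)=-\int_{\Sigma(\tau)}J^0+\frac12\sum_{j=1}^2\Re\langle v_{s_j},v_{s_j'}\rangle .
\]
Clearly $|\mathcal Q|\les\E$. Apart from the terms containing $w$,
\[
-J^0=\tfrac12X^0\big(\alpha\pi^2+\gamma^{ij}\pr_i\psi\pr_j\psi\big)+\pi\,(X^0b^j+X^j)\pr_j\psi .
\]
Splitting $\xi(X)/\kappa$ into even and odd parts, as in the proof of \eqref{eq:V}, we find
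\[
-\int\chi_0^2J^0=\tfrac12\big[\chi_0^2\,\xi(X)/\kappa\big]+O(\ep\E+\ell^{1/2}\E^{1/2}).
\]
Up to the same errors, $\mathcal Q$ is therefore $-\int(1-\chi_0^2)J^0+\frac12[\chi_0^2e/\kappa]$. Since $e>0$, the second term is at least $c\|\chi_0v\|^2-C\ell$. For the first we use Lemma \ref{lem:mult}, with $A$ large, and Hardy's inequality $\int_{r\ge R}r^{-2}\psi^2\le4\int_{r\ge R}|\pr_r\psi|^2$. With \eqref{eq:equiv}, we obtain
\begin{equation}\label{eq:coer}
\mathcal Q\ge c\,\E-C\ell .
\end{equation}

\step2 \emph{The bulk term.} The form $\KK_0$ vanishes near $\Mtrap$. So, up to $O(\psi^2)$, $\chi_0^2\KK_0$ is a finite sum of products $(V\psi)(V'\psi)$, with $V,V'$ as in \eqref{eq:V}. Use $2\,\Re z\,\Re z'=\Re(z\bar z')+\Re(zz')$, then \eqref{eq:osc}, and the identity $\frac12H_{p_0}\xi(X)=-\kappa\sH\xi(X)$. This gives
\[
\int_{\Sigma(\tau)}\chi_0^2\KK_0=-\tfrac12\big[\chi_0^2\kappa^{-1}\sH\xi(X)\big]+\frac d{d\tau}O(\ell^{1/2}\E^{1/2})+O(\mm^{1/2}\Err+\Err^2).
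\]
By \eqref{eq:egorov}, the second term of $\mathcal Q$ has derivative $\frac12[\kappa^{-1}\sH(e-\xi(X))]+O(\mm^{1/2}\Err)$.

We now integrate \eqref{eq:div} over $\MM(\tau_1,\tau)\cap\{\tau+r\le\rho\}$. The fluxes of $X$ through $\mathcal A$ and $\mathcal S_\rho$ are nonnegative. The terms containing $w$ on $\mathcal S_\rho$ tend to $0$ along a sequence $\rho\to\infty$, because $\int_{\MM(\tau_1,\tau_2)}r^{-2}\psi^2$ and $\mathbf F[\psi]$ are finite. With Lemma \ref{lem:err}, we get
\begin{multline*}
\mathcal Q(\tau)+\int_{\MM(\tau_1,\tau)}(1-\chi_0^2)\KK_0+\frac12\int_{\tau_1}^\tau\big[-\chi_0^2\kappa^{-1}\sH e\big]\\
\les\DD+(\DD\,\M)^{1/2}+\ep\,\EM+\sup(\ell\,\E)^{1/2}+\int_{\tau_1}^{\tau_2}\big(\mm^{1/2}\Err+\Err^2\big).
\end{multline*}
By Proposition \ref{prop:e}(3), $-\chi_0^2\kappa^{-1}\sH e=\tilde c_1s_1^2+\tilde c_2s_2^2$ with $\tilde c_j\gtrsim1$. So the two integrals on the left are together at least $\int(c\,\mm-C\ell)$. Also $\int\Err^2\les\int\ell+\ep\mathcal X+\DD$. Using \eqref{eq:coer} and \eqref{eq:X}, we conclude for small $\ep$ that
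\begin{equation}\label{eq:X2}
\mathcal X\les\DD+\sup\ell+\int_{\tau_1}^{\tau_2}\ell .
\end{equation}

\step3 \emph{The terms containing $\ell$.} Let $\ell_0=\|\psi\|^2_{L^2(r\le R)}$ and $\ell_1=\|\varpi\|^2_{-1}$. By \eqref{eq:system}, $|\frac d{d\tau}\ell_j^{1/2}|\les\E^{1/2}+\|\chi f\|$. Averaging over time intervals of length $s\le1$ gives
\begin{equation}\label{eq:supl}
\sup\ell_j\les\DD+s^2\mathcal X+s^{-1}\int\ell_j,\qquad j=0,1 .
\end{equation}
Multiplication by a Lipschitz function is bounded on $H^{-1}$. So \eqref{eq:system} also gives $\|\pr_\tau\varpi\|_{-2}\les\mm^{1/2}+\|\chi f\|$, and
\[
\frac d{d\tau}\big\langle\alpha^{-1}u,\langle D\rangle^{-2}\varpi\big\rangle=\ell_1+O\big(\ell_0^{1/2}(\mm^{1/2}+\|\chi f\|)\big).
\]
Hence $\int\ell_1\les(\sup\ell_0+\int\ell_0)^{1/2}(\mathcal X+\DD)^{1/2}$. Together with \eqref{eq:supl}, this bounds $\sup\ell+\int\ell$ by $\varepsilon\mathcal X+C_\varepsilon(\DD+\int\ell_0)$, for any $\varepsilon>0$. Inserting this in \eqref{eq:X2} proves Theorem \ref{thm:cond}. \qed

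\section{Proof of Proposition \ref{prop:low}}\label{sec:low}

\step1 \emph{Reduction to a weak norm.} Let $d_0>0$ be small and $r_+\dhor\le d_0$. By the Sobolev inequality in $r$,
\[
\int_{r\le r_++d_0}\psi^2\le Cd_0\,\M[\psi],
\]
with $C$ independent of $d_0$ and $\dhor$. Fix $d_0$ with $Cd_0\le\varepsilon_0/3$, and let $\Omega_0=\{r_++d_0<r<R\}$.

By the Aubin--Lions lemma, the functions with $\psi\in L^2H^{1/2}$ and $\pr_\tau\psi\in L^2H^{-1}$ embed compactly in $L^2((0,1)\times\Omega_0)$. Apply Ehrling's inequality on each unit time interval, and sum. With $\mathcal O=(\tau_1,\tau_2)\times\Omega_0$ and $H^{-2}=(H^2_0)^*$, this gives
\[
\int_{\mathcal O}\psi^2\le\frac{\varepsilon_0}3\EMt[\psi]+C_{\varepsilon_0}\|\psi\|^2_{H^{-2}(\mathcal O)} .
\]
It therefore suffices to prove, for all $f_*\in C_c^\infty(\mathcal O)$ with $\|f_*\|_{H^2}=1$ and all $0<d<d_0/2$,
\begin{equation}\label{eq:weak}
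\Big|\int f_*\psi\Big|\les\big(d^{1/2}+C_d\,\ep\big)\EM[\psi]^{1/2}+C_d\,\DD^{1/2}.
\end{equation}
Indeed, we then choose $d$, and finally $\ep$, small.

\step2 \emph{The advanced solution.} Let $\varphi$ be the advanced solution of $P_0\varphi=f_*$ in $r>r_+$. It vanishes near $\Sigma(\tau_2)$, and $r$ is bounded on its support in $\tau\ge\tau_1$. With $V=(r^2+a^2)\pr_t+a\pr_\phi$, let
\[
\pr_r^{\rm in}=\bar\pr_r-\Delta^{-1}V,\qquad\pr_r^{\rm out}=\bar\pr_r+\Delta^{-1}V .
\]
The first is smooth at the future horizon. The isometry $(t,\phi)\mapsto(-t,-\phi)$ exchanges the two, and maps $\varphi$ to a retarded solution. So Corollary \ref{cor:kerr} gives
\begin{equation}\label{eq:adv}
\int_{r_+<r\le R+1}\big(\varphi^2+|\pr_r^{\rm out}\varphi|^2\big)\les1,\qquad\int_{r\ge r_++d}r^{-1-\de}|\pr\varphi|^2\le C_d .
\end{equation}
Next, integrate \eqref{eq:div} for $\varphi$ in Kerr backwards from $\Sigma(\tau_2)$, with $w=0$ and with $X=\pr_\tau$ cut off to $r\ge R$. This bounds $\int_{\Sigma(\tau)\cap\{r\ge R+1\}}|\pr_x\varphi|^2$ uniformly in $\tau$. Hence $\int_{r\ge r_++d}n[\varphi]^2\le C_d$, with $n$ as in \eqref{eq:hbound}.

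\step3 \emph{Green's identity.} Split $f=f'+f''$ by a cutoff, with $f'$ supported in $r\le R+1$ and $f''$ in $r\ge R$. Let $\psi_0$ solve $P_0\psi_0=f''$, with
\[
\psi_0=\psi,\qquad G_0^{0\nu}\pr_\nu\psi_0=G^{0\nu}\pr_\nu\psi\qquad\text{on }\Sigma(\tau_1).
\]
By \eqref{eq:G0} and Assumption \ref{ass}, $\E[\psi_0](\tau_1)\les\E[\psi](\tau_1)$. So the left-hand side in Theorem \ref{thm:kerr} for $\psi_0$ is $\les\DD$.

The difference $\psi'=\psi-\psi_0$ satisfies $\pr_\mu(G_0^{\mu\nu}\pr_\nu\psi'+h^{\mu\nu}\pr_\nu\psi)=f'$. Both $\psi'$ and the $\mu=0$ component of the bracket vanish on $\Sigma(\tau_1)$. Let $\zeta(r)$ vanish for $r\le r_++d$ and equal $1$ for $r\ge r_++2d$, with $|\zeta'|\les d^{-1}$. Test the equation of $\psi'$ with $\zeta\varphi$, and that of $\varphi$ with $\zeta\psi'$. No boundary terms appear, and subtracting gives
\begin{equation}\label{eq:green}
\int f_*\psi'=\int f'\zeta\varphi+\int h\big(d\psi,d(\zeta\varphi)\big)+\int\frac{\zeta'}{r^2}\big(\varphi\,\Delta\bar\pr_r\psi'-\psi'\,\Delta\bar\pr_r\varphi\big).
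\end{equation}

The first term is $O(\DD^{1/2})$. For the second, use \eqref{eq:hbound} outside $\Mtrap$ and $|h|\le\beta^{1/2}$ on $\Mtrap$. By Step 2, it is at most $C_d(\ep\,\EM^{1/2}+\DD^{1/2})$. In the third term, write
\[
\varphi\,\Delta\bar\pr_r\psi'-\psi'\,\Delta\bar\pr_r\varphi=\Delta\big(\varphi\,\pr_r^{\rm in}\psi'-\psi'\,\pr_r^{\rm out}\varphi\big)+V(\varphi\psi').
\]
The last term integrates to zero, since $\varphi\psi'$ vanishes at $\tau_1$ and at $\tau_2$. Moreover $|\zeta'\Delta|\les1$. On $\operatorname{supp}\zeta'$, the Sobolev inequality in $r$ and \eqref{eq:adv} give $\int\varphi^2\les d$ and $\int|\psi'|^2\les d\,(\M+\DD)$. So the third term is $O(d^{1/2}(\M+\DD)^{1/2})$. Since $|\int f_*\psi_0|\les\DD^{1/2}$, this proves \eqref{eq:weak}. \qed

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

We use Gaussian beams \cite{Ra,Sb}, corrected to exact solutions by Lemma \ref{lem:local}. Let $(x(\tau),\xi(\tau))$, $1\le\tau\le T$, be a null bicharacteristic of a smooth metric. Then there is a sequence of complex solutions $\psi_j$ of $\Box_\g\psi_j=0$ such that, uniformly on $[1,T]$ and for every compactly supported vectorfield $V$,
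\begin{equation}\label{eq:beam}
\lim_j\E[\psi_j](\tau)\simeq|\xi(\tau)|,\qquad\lim_j\int_{\Sigma(\tau)}|V\psi_j|^2=\frac{\xi(V)^2}{|G^{0\nu}\xi_\nu|}.
\end{equation}
For curves in $\Mtrap$ and small $|h|$, the implicit constant depends only on $a$, $m$ and $I$.

Kerr has an equatorial circular null geodesic $r=r_0$, $\phi=\Omega_0\tau$. Let $y=\pm(\phi-\Omega_0\tau)$. The momentum of this geodesic has no $dr$ or $d\theta$ component and annihilates the tangent vector. It is therefore a constant multiple of $dy$. Choose the sign so that $dy\in\CC$ along the curve, and let $\kappa_*=-G_0^{0\nu}\pr_\nu y>0$ there.

Let $\zeta(r)$ be supported in $I$ and equal to $1$ near $r_0$. Let $\varrho(\tau)$ be the average of $\mathfrak r$ over $[\tau,\tau+1]$ against a fixed smooth bump function. Then
\[
\mathfrak r(\tau+1)\le\varrho(\tau)\le\mathfrak r(\tau),\qquad|\varrho^{(j)}(\tau)|\les_j\mathfrak r(\tau)-\mathfrak r(\tau+1)\quad(j\ge1).
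\]

\emph{Parts (1) and (3).} For a function $\mu(\tau)$ and an integer $n\ge1$, take
\[
h=\mu(\tau)\,\zeta(r)\sin(ny)\,\pr_\phi\otimes\pr_\phi .
\]
Over the circular orbit, $p=p_0$, and $H_p-H_{p_0}$ only changes the momentum, at the rate $-n\mu\,\xi_\phi^2\,dy$. So the same curve, with $\xi=\omega(\tau)\,dy$, is a null bicharacteristic of $p$ provided that $\omega'=n\mu\omega/(2\kappa_*)$. Thus
\[
\omega(\tau)=\omega(1)\exp\Big(\frac n{2\kappa_*}\int_1^\tau\mu\Big).
\]
By \eqref{eq:beam}, the choice $n=1$, $\mu=\ep\varrho$ proves (1). The choice $\mu=n^{-1}\log n\cdot\mu_0$, with $0\le\mu_0\in C_c^\infty(1,2)$ nonzero, proves (3). Failure of energy estimates below Lipschitz regularity is classical \cite{CDS}.

\emph{Part (2).} Let $\g$ be the pullback of $\gam$ under $\phi\mapsto\phi+\ep\varrho(\tau)(r-r_0)\zeta(r)$. Then $|\pr^jh|\les_j\ep\mathfrak r$, and $|\pr_\tau h|\les\ep(|\varrho'|+|\varrho''|)$ is integrable. The circular orbit is unchanged, and its momentum becomes $dy\pm\ep\varrho\,dr$. Apply \eqref{eq:beam} with $V=\zeta\pr_r$ and integrate in $\tau$. \qed

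\begin{remark}
The example in (2) is a change of coordinates. It shows that square integrability is needed for a Morawetz norm written in the background coordinates, as in \cite{MS} and here. The growth in (1) is a true blueshift.
\end{remark}

\section{Proof of Theorem \ref{thm:nodecay}}\label{sec:nodecay}

Let $\DD_1$ be the right-hand side of \eqref{eq:nodecay}, and let $\YY=\int_{\Mtrap}|\pr\psi|^2$. Assumption \ref{ass} holds and $\beta\les\ep$. So Theorem \ref{thm:main} gives
\begin{equation}\label{eq:Y0}
\EMF[\psi]\les\DD_1+(\DD_1\YY)^{1/2}+\ep\YY .
\end{equation}
We must show that $\YY\les\DD_1$. We may assume $\tau_1=0$ and, by Lemma \ref{lem:local}, $\tau_2\ge1$. The estimates from the pseudodifferential calculus used below involve a fixed finite number of derivatives of the symbols. This determines $N$.

\subsection{Reduction to a global-in-time problem}

Multiply $h$ by a cutoff at a large scale in $(\tau,r)$, keeping $f$ and the Cauchy data. This preserves \eqref{eq:assN} up to a constant, and leaves $\psi$ unchanged on $\Mtrap(0,\tau_2)$. It changes $\pr_\tau^2\psi$ on $\Sigma(0)$ by $O(|\pr^{\le1}\pr\psi|)$, so $\DD_1$ grows at most by a fixed factor. Thus we may assume that $h$ has compact support.

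Let $\zeta_1(r)$ vanish for $r\le11m$ and equal $1$ for $r\ge12m$. Let $\psi'$ solve the equation with perturbation $\zeta_1h$, source $\zeta_1f$ and data $\zeta_1(\psi,\pr_\tau\psi)$. Apply Theorem \ref{thm:main}, with $\beta=0$, to $\psi'$ and $\pr_\tau\psi'$. The commutator with $\pr_\tau$ is $O(\ep r^{-2}|\pr^{\le1}\pr\psi'|)$, and is supported in $r\ge11m$. There $G^{ij}$ is elliptic, so interior estimates on $\Sigma(\tau)$ give
\[
\int_{r\ge11m}r^{-1-\de}|\pr^2\psi'|^2\les\M[\psi']+\M[\pr_\tau\psi']+\DD_1 .
\]
The commutator is therefore absorbed, and all these quantities are $\les\DD_1$.

Let $\zeta_2(r)$ vanish for $r\le13m$ and equal $1$ for $r\ge14m$. Then $\psi-\zeta_2\psi'$ has data and source supported in $r\le14m$. They are bounded in $H^2\times H^1$ and in $H^1$ by $\DD_1^{1/2}$. Cut this function off on a short initial time interval, using the local $H^2$ estimate and finite speed of propagation. Then extend its source beyond $\tau_2$, boundedly in $H^1$.

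We are reduced to the following case: $h$ and $f$ have compact support, $f$ is supported in $r\le15m$, $\psi=0$ for $\tau\le0$, $\tau_2=\infty$, and $\DD_1\simeq\|f\|^2_{H^1}$. Now $P_0\psi$ has compact support. So $\YY<\infty$ by Corollary \ref{cor:kerr}, and $\M<\infty$ by \eqref{eq:Y0}. By \eqref{eq:Y0} again, it suffices to prove
\begin{equation}\label{eq:goal}
\YY\les\M[\psi]+\|f\|^2_{H^1}.
\end{equation}

\subsection{The perturbed unstable manifold}

Let $\CC_h$ be the half-cone of $p$ close to $\CC$. Near $K$, we identify both cones, modulo dilations, with $\R_\tau\times S^*\R^3$.

Near $K$, the function $W(\cdot,\xi_0,\xi_\phi)$ has a nondegenerate minimum at the radius $r_*$ where $\sigma=0$. So $W-W(r_*)=\varsigma^2$, with $\varsigma$ smooth and $\pr_r\varsigma>0$. Let $y=(\eta+\varsigma)/\xi_0$ and $y'=(\eta-\varsigma)/\xi_0$ on $\CC$. By \eqref{eq:flow},
\[
\sH y=-\nu y,\qquad\sH y'=\nu y',\qquad\nu\ge\nu_0>0 .
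\]
For small $d$, let $\Gamma=\{y=0,\ |y'|\le d\}$. We identify a neighborhood $\mathcal U$ of $K$ with $[-d,d]\times\Gamma\ni(y,z)$. The next lemma is a time dependent form of Fenichel's persistence theorem \cite{Fe}.

\begin{lemma}\label{lem:unstable}
For $d$ and then $\ep$ small, there is a function $y_h$ on $\R\times\mathcal U$ with $\|y_h-y\|_{C^{N-2}}\les\ep$, such that $H_py_h=\nu_h|\xi|\,y_h$ on $\CC_h$, with $\nu_h\simeq1$.
\end{lemma}

\begin{proof}
Let $\mathsf Z_0=\sH|_\Gamma$, with flow $\Phi_t$. Trapping in subextremal Kerr is $r$-normally hyperbolic for every $r$: the differential $D\Phi_t|_{TK}$ grows more slowly than any exponential \cite[Section 3.2]{Dy1}. Since $D\Phi_{-t}$ contracts $T\Gamma/TK$, the same is true of $D\Phi_{-t}$ on $T\Gamma|_K$, as $t\to+\infty$.

Let $\nu_1=\nu_0/(4N)$, and define a metric on $\Gamma$ by $|V|^2=\int_0^Te^{-2\nu_1t}|D\Phi_{-t}V|_0^2\,dt$. For $T$ large and $d$ small, $|D\Phi_{-T}V|_0\le e^{\nu_1T}|V|_0$ on $\Gamma$. Hence the Levi-Civita connection $\mathsf D$ of this metric satisfies
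\begin{equation}\label{eq:adapted}
\langle\mathsf D_V\mathsf Z_0,V\rangle\ge-\nu_1|V|^2 .
\end{equation}

Write the flow on $\CC_h$ as $\dot y=\mathsf Y(\tau,y,z)$, $\dot z=\mathsf Z(\tau,y,z)$. It is $O(\ep)$ close to the Kerr flow in $C^{N-1}$. A graph $y=\mathsf w(\tau,z)$ is invariant if
\[
\pr_\tau\mathsf w+\mathsf Z(\tau,\mathsf w,z)\cdot d_z\mathsf w=\mathsf Y(\tau,\mathsf w,z).
\]
We solve this by characteristics, with $\mathsf w=0$ to the past of the support of $h$. While $\mathsf w$ is small, $\mathsf Z$ points outward on $\pr\Gamma$, so backward characteristics stay in $\Gamma$.

Let $\mathsf n_j$ be the supremum of $|\mathsf D^j\mathsf w|$ up to the current time, and assume $\mathsf n:=\sum_{j\le N-2}\mathsf n_j\le1$. Differentiate the equation $j\le N-2$ times and use \eqref{eq:adapted}. Along characteristics,
\[
\frac d{d\tau}|\mathsf D^j\mathsf w|\le-(\nu_0-j\nu_1)|\mathsf D^j\mathsf w|+C\Big(\ep+\mathsf n^2+\sum_{i<j}\mathsf n_i\Big).
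\]
Induction on $j$ gives $\mathsf n\les\ep+\mathsf n^2$. By continuity, $\mathsf w$ is global and $\mathsf n\les\ep$. Its $\tau$ derivatives are bounded using the equation.

Set $y_h=y-\mathsf w$. Subtracting the equations for $y$ and $\mathsf w$ gives $\dot y_h=-(\nu+O(\ep))y_h$. Since $H_p\tau\simeq-|\xi|$, the lemma follows.
\end{proof}

\subsection{A monotone symbol of order three}

Extend $e$ to a conic neighborhood of $\CC$ by keeping $e-\xi(X)$ independent of $\xi_0$. Let $\upsilon=A\xi_0/e$. On $\CC$, this function equals $1$ on $K$, and increases strictly along $\sH$ wherever it is positive, off $K$. Backward orbits in $\Gamma$ tend to $K$, so $\upsilon>1$ on $\pr\Gamma$. Choose small $d_1,d_2>0$, with $2d_1<d$, such that $\upsilon\ge1+3d_2$ on $[-2d_1,2d_1]\times\pr\Gamma$.

Let $\Theta$ be nonincreasing, equal to $1$ on $(-\infty,1+d_2]$ and to $0$ on $[1+2d_2,\infty)$. Let $\Xi$ be even, with $s\Xi'(s)\ge0$, equal to $s^2$ for $|s|\le d_1/2$ and constant for $|s|\ge d_1$. On the support of $\Theta(\upsilon)$, the function $\Xi(y_h)$ equals this constant near $\pr\mathcal U$. We extend it by this constant outside $\mathcal U$.

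Let $t_*$ equal $\tau$ for $r\le R$, and $\tau+r$ up to a constant for large $r$, with $dt_*$ a convex combination of $d\tau$ and $d\tau+dr$. If the transition takes place at large $r$, then $dt_*$ is uniformly timelike. For large $\rho$, set $\chi_\rho=\chi_{\mathcal A}(r)\chi_*(t_*/\rho)$. Here $\chi_{\mathcal A}$ increases from $0$ to $1$ inside $(r_+(1-\dhor),r_+)$, and $\chi_*$ decreases from $1$ to $0$ inside $(1,2)$. On $\CC_h$, define
\[
q=\chi_\rho^2\,e^3\,\Theta(\upsilon)\,\Xi(y_h).
\]

Let $U\subset\mathcal U$ be a neighborhood of $K$ on which $|y|<d_1/4$ and $\upsilon<1+d_2/2$. Outside $U$, Proposition \ref{prop:e} and Lemma \ref{lem:mult} give $H_{p_0}e\gtrsim r^{-1-\de}|\xi|^2$ on $\CC$. Passing to $p$ and $\CC_h$ changes $H_{p_0}e$ and $H_{p_0}\xi_0=0$ by $O(\ep r^{-2}|\xi|^2)$. So, for small $\ep$, we have $H_pe\gtrsim r^{-1-\de}|\xi|^2$ outside $U$, $H_pe\ge-C\ep|\xi|^2$ in $U$, and $H_p\Theta(\upsilon)\ge0$.

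Also $H_p\chi_\rho\ge0$, because $t_*$ and $-r$ are time functions where the cutoffs vary. By Lemma \ref{lem:unstable}, $H_p\Xi(y_h)\ge0$, and this equals $2\nu_h|\xi|y_h^2$ in $U$. Therefore, uniformly in $\rho$,
\begin{equation}\label{eq:q}
H_pq\gtrsim r^{-1-\de}|\xi|\,q\quad\text{on }\CC_h,\qquad q=\chi_\rho^2e^3y_h^2\quad\text{in }U .
\end{equation}

\subsection{The positive commutator estimate}

We work on $\R^4$ in the coordinates $(t_*,x)$, extending $P$ smoothly beyond $\mathcal A$. In these coordinates, $G$ is constant up to a symbol of order $-1$ in $r$. Let $r_\rho\simeq\min(\langle r\rangle,\rho)$, and let $S^{j,l}$ be the class defined by
\[
|\pr_{t_*,x}^\alpha\pr_\xi^{\alpha'}s|\les r_\rho^{\,l-|\alpha|}\langle\xi\rangle^{j-|\alpha'|}.
\]
The Weyl calculus and the Fefferman--Phong inequality \cite[Sections 18.5 and 18.6]{Ho} hold in these classes, uniformly in $\rho$. From now on $\Op$ and $\|\cdot\|$ refer to $\R^4$.

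Let $\tilde\psi=\tilde\chi_\rho\psi$, where $\tilde\chi_\rho$ is a cutoff of the same type as $\chi_\rho$ and equal to $1$ near its support. Then $\tilde\psi\in C_c^\infty(\R^4)$, and $r\les\rho$ on its support.

All our symbols are cut off to $|\xi|\ge1$. Modulo $S^{-\infty,-\infty}$, they therefore see only the part of $\tilde\psi$ with frequency at least $\frac12$, which is controlled by $\pr\tilde\psi$. So a remainder in $S^{2,-2}$ contributes to a quadratic form in $\tilde\psi$ at most
\[
\int r^{-2}|\pr\tilde\psi|^2+r^{-4}\tilde\psi^2\les\M+\YY .
\]
By the Fefferman--Phong inequality, a nonnegative $s\in S^{4,-1}$ satisfies $\langle\Op(s)\tilde\psi,\tilde\psi\rangle\ge-C(\M+\YY)$.

Extend $q$ to a symbol in $S^{3,0}$ supported near $\CC_h$. Let $\zeta$ be a conic cutoff equal to $1$ near $K$ and supported over $U$, near $\CC$. Let $\zeta_3(r)$ have compact support and equal $1$ for $r\le15m$. Set
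\[
\Phi=\zeta\,y_h\,\xi_0^2,\qquad q_1=\chi_\rho\Phi,\qquad q_2=\zeta_3\,q/|\xi| .
\]
By \eqref{eq:q}, $H_pq-c(q_1^2+q_2^2)\ge0$ on $\CC_h$, for small $c>0$. Extend this restriction to a nonnegative symbol $s\in S^{4,-1}$, constant along $\xi+\R\,dt_*$ near $\CC_h$. The difference vanishes on $\CC_h$, so it is divisible by $p$:
\[
H_pq=c(q_1^2+q_2^2)+s+p\,s'\quad\text{modulo }S^{2,-2},\qquad s'\in S^{2,-1}.
\]
The remainder comes from the low frequency cutoff, since $\pr_xp\in S^{2,-2}$.

Modulo $S^{2,-2}$, the operators $-i[P,\Op(q)]$ and $-\frac12(P\Op(s')+\Op(s')P)$ have symbols $H_pq$ and $ps'$. Hence
\[
\|\Op(q_1)\tilde\psi\|^2+\|\Op(q_2)\tilde\psi\|^2\les\big|\langle P\tilde\psi,\Op(q)\tilde\psi\rangle\big|+\big|\langle P\tilde\psi,\Op(s')\tilde\psi\rangle\big|+\M+\YY .
\]
Here $P\tilde\psi=\tilde\chi_\rho f+[P,\tilde\chi_\rho]\psi$. The second term is supported away from $q$ and $s'$, and contributes $O(\M+\YY)$. The first contributes $\les\|f\|_{H^1}\big(\|\Op(q_2)\tilde\psi\|+(\M+\YY)^{1/2}\big)$. We conclude that
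\begin{equation}\label{eq:gain2}
\|\Op(q_1)\tilde\psi\|^2\les\M+\YY+\|f\|^2_{H^1}.
\end{equation}

\subsection{End of the proof}

Let $u=\chi_\rho\chi_I\psi$, where $\chi_I(r)$ equals $1$ on $I$ and is supported close to $I$. Then
\[
\|\pr_ru\|^2+\|Zu\|^2+\|u\|^2\les\M,\qquad\|Pu\|^2_{H^{-1}}\les\M+\|f\|^2,
\]
and $\|\Op(\Phi)u\|^2$ obeys the bound \eqref{eq:gain2}.

Let $\xi_r=\xi(\pr_r)$ and $s_*=\{\xi_r,\Phi\}$. Since $\pr_r\varsigma>0$ and $y_h$ is $C^1$ close to $y$, we have $s_*\gtrsim|\xi|^2$ near $K$. The set $\{\xi_r=\sigma=p_0=0\}$ is $K\cup(-K)$. So, near the support of $\chi_I$ and for $C$ large,
\[
s_*(\xi)+s_*(-\xi)+C\big(\xi_r^2+\sigma^2+|\xi|^{-2}p^2\big)\gtrsim|\xi|^2 .
\]
As $u$ is real, the first two terms define the same quadratic form on $u$. To leading order, this form is $\langle[\pr_r,\Op(\Phi)]u,u\rangle$, which is $\les\|\Op(\Phi)u\|(\|\pr_ru\|+\|u\|)$. G\aa rding's inequality now gives
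\[
\|u\|^2_{H^1}\les\big(\M+\YY+\|f\|^2_{H^1}\big)^{1/2}\M^{1/2}+\M+\|f\|^2 .
\]
Letting $\rho\to\infty$, we obtain the same bound for $\YY$. Since $\YY<\infty$, this yields \eqref{eq:goal} and proves Theorem \ref{thm:nodecay}. \qed

\end{document}
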